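\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\one}{\mathbf{1}}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\phi}{\varphi}

\begin{document}

\title[Uniqueness of HLS optimizers]{Uniqueness of optimizers in the Hardy-Littlewood-Sobolev inequality\\ for all exponents}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The optimizers of the Hardy-Littlewood-Sobolev inequality are shown to be unique up to symmetries, and non-degenerate, in every dimension $N$, for every $0<\lambda<N$ and for all admissible Lebesgue exponents. The same holds with the power weights of Stein and Weiss. Off the diagonal, uniqueness was known only for $\lambda\leq N-2$, where the radial kernel is totally positive of order two.
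\end{abstract}

\maketitle

\section{Introduction}

Frank and Lieb \cite{FrLi} gave a rearrangement-free proof of Lieb's theorem \cite{Li} that the diagonal Hardy-Littlewood-Sobolev (HLS) inequality has exactly one optimizer, up to symmetries. Both proofs depend on conformal invariance. Off the diagonal this invariance is lost, and no formula for the optimizers is known. We shall see that uniqueness survives nevertheless.

We allow weights and consider the inequality of Stein and Weiss \cite{StWe},
\begin{equation}\label{eq:hls}
\boxed{\ \Big|\iint_{\R^N\times\R^N}\frac{\overline{G(x)}\,F(y)}{|x|^\beta\,|x-y|^\lambda\,|y|^\alpha}\,dx\,dy\Big|\leq \mathcal C\,\|F\|_p\,\|G\|_r\ }
\end{equation}
with its sharp constant $\mathcal C$. Throughout, $N\geq1$, $0<\lambda<N$, $1<p,r<\infty$ and, with primes denoting dual exponents,
\begin{equation}\label{eq:par}
0\leq\alpha<\frac N{p'}\,,\qquad 0\leq\beta<\frac N{r'}\,,\qquad \frac1p+\frac1r=2-\frac{\lambda+\alpha+\beta}N>1\,.
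\end{equation}
This is the range in which Lieb proved that optimizers exist \cite[Thms.~2.3 and 5.1]{Li}. The HLS inequality is the case $\alpha=\beta=0$, and \cite{FrLi} assumes $p=r$ in addition. If $\T$ denotes the operator with the kernel in \eqref{eq:hls}, the Euler-Lagrange system is
\begin{equation}\label{eq:el}
\T F=G^{r-1}\,,\qquad \T^*G=F^{p-1}\,,\qquad 0<F\in L^p(\R^N)\,,\quad 0<G\in L^r(\R^N)\,.
\end{equation}

Here is what is known about this system. In the conformal case its solutions were classified in \cite{CLO,YLi}. In general they are radial and decreasing, by theorems of Hang \cite{Ha} without weights and of Onodera \cite{On} with weights. Their uniqueness in the unweighted case is conjectured, for instance, in \cite{CHL}.

For $\lambda=N-2$ the system is local. Without weights, its ground states are unique \cite{HuVo} and non-degenerate \cite{FKP}; see \cite{GHPY} for solutions without integrability assumptions and \cite{ChLi} for weights. For $\lambda>N-2$, $p=r$ and $\alpha=\beta$, the problem is dual to the fractional Hardy-Sobolev inequality, whose minimizers are unique and non-degenerate \cite{MuNa}. That result, like the earlier one in \cite{FLS}, concerns a single equation.

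The closest work is a recent preprint of H.~Lu \cite{Lu}. For $N\geq3$, $\lambda\leq N-2$ and $\alpha=\beta=0$, it proves uniqueness for \eqref{eq:el} and non-degeneracy among radial functions. The proof rests on the log-concavity of the radial kernel in the variable $\log|x|$, that is, on total positivity of order two. For $N-2<\lambda<N$, and hence for every $\lambda$ in dimensions one and two, this property fails. The kernel is then strictly log-\emph{convex} on each half-line, and it is unbounded if $\lambda\geq N-1$.

In this paper we treat the whole range \eqref{eq:par}. The main new tool is a comparison principle for $\lambda>N-2$. It orders two solutions through the ratio of their masses in balls, and it is proved by grafting the inner part of a solution onto the outer part of an optimizer.

\section{Main result}

Our main theorem reads as follows.

\begin{theorem}\label{main}
Assume \eqref{eq:par}. There is a radial solution $(F_*,G_*)$ of \eqref{eq:el} such that the solutions of \eqref{eq:el} are precisely the pairs
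\begin{equation}\label{eq:orbit}
F(x)=\sigma^{N/p}F_*(\sigma(x-x_0))\,,\qquad G(x)=\sigma^{N/r}G_*(\sigma(x-x_0))
\end{equation}
with $\sigma>0$ and $x_0\in\R^N$, where $x_0=0$ if $\alpha+\beta>0$. Two non-zero functions give equality in \eqref{eq:hls} if and only if they are of the form $cF$, $c'G$ with $c,c'\in\C$ and $(F,G)$ as in \eqref{eq:orbit}.
\end{theorem}

Thus every solution of \eqref{eq:el} is an optimizer, and $\mathcal C=(\int F^p)^{1-1/p-1/r}$. For $\alpha=\beta=0$ and $p=r$, a multiple of $F=G=(1+|x|^2)^{-(2N-\lambda)/2}$ is a solution, and we recover the main theorem of \cite{FrLi}. We do not obtain a closed expression for $\mathcal C$ in general.

The second theorem concerns the linearization of \eqref{eq:el} in the direction $(F\xi,G\eta)$.

\begin{theorem}\label{nondeg}
Assume \eqref{eq:par} and let $(F,G)=(F_*,G_*)$. The space of solutions $(\xi,\eta)\in L^2(F^pdx)\times L^2(G^rdx)$ of
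\begin{equation}\label{eq:lin}
\T(F\xi)=(r-1)\,G^{r-1}\eta\,,\qquad \T^*(G\eta)=(p-1)\,F^{p-1}\xi
\end{equation}
is spanned by $\big(\frac Np+\frac{x\cdot\nabla F}F,\frac Nr+\frac{x\cdot\nabla G}G\big)$ and, if $\alpha=\beta=0$, the $N$ pairs $\big(\frac{\partial_jF}F,\frac{\partial_jG}G\big)$.
\end{theorem}

We shall work on the line, in the variable $t=\log|x|$ (see Appendix \ref{sec:equiv}). Put
$$
a=p'-1\,,\qquad b=r'-1\,,\qquad A=\frac N{r'}-\beta\,,\qquad B=\frac N{p'}-\alpha\,.
$$
These numbers are positive, and \eqref{eq:par} gives
\begin{equation}\label{eq:ab}
ab>1\,,\qquad A+B=\lambda\,,\qquad aB\leq A+N-\lambda\,,\qquad bA\leq B+N-\lambda\,.
\end{equation}
Let
$$
m(\rho)=\int_{\Sph^{N-1}}(1-2\rho\,\omega_1+\rho^2)^{-\lambda/2}\,d\omega\,,\qquad m_0=m(0)\,,\qquad K(t)=e^{At}m(e^t)\,.
$$
Since $m(1/\rho)=\rho^\lambda m(\rho)$, we have $\check K(t):=K(-t)=e^{Bt}m(e^t)$. We write
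$$
J(f,g)=\iint_{\R\times\R}g(x)K(x-y)f(y)\,dx\,dy\,.
$$
A \emph{profile} is a pair of positive functions $f\in L^p(\R)$, $g\in L^r(\R)$ such that
\begin{equation}\label{eq:line}
u:=g^{r-1}=K*f\,,\qquad v:=f^{p-1}=\check K*g\,,
\end{equation}
and such that $U(t):=e^{-At}u(t)$ and $V(t):=e^{-Bt}v(t)$ are strictly decreasing. Note that $f=v^a$ and $g=u^b$. A profile is \emph{optimal} if it maximizes $J(f,g)/(\|f\|_p\|g\|_r)$ among all pairs of non-zero functions. Theorem \ref{main} is a consequence of

\begin{theorem}\label{mainline}
If $(f_1,g_1)$ is an optimal profile, then every profile $(f_0,g_0)$ is a translate of it.
\end{theorem}

The problem is unchanged by the exchange
$$
(f,p,a,u,U,A,K)\longleftrightarrow(g,r,b,v,V,B,\check K)\,.
$$
Every statement therefore has a \emph{dual} one, which we use freely. We write $\sim$ if a ratio tends to one, and $\asymp$ if it lies between two positive constants. The next two lemmas are proved in the appendices.

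\begin{lemma}\label{kernel}
The kernel $K$ belongs to $L^1\cap L^\theta$ for some $\theta>1$, is continuous away from $0$, and satisfies $K(t)\geq c\min\{e^{At},e^{-Bt}\}$. Moreover, $K(t)\sim m_0e^{At}$ as $t\to-\infty$ and $K(t)\sim m_0e^{-Bt}$ as $t\to+\infty$.
\begin{enumerate}
\item[(a)] If $\lambda\leq N-2$, then $K$ is log-concave. Thus $\ell:=K'/K$ is non-increasing with $\ell(-\infty)=A$ and $\ell(+\infty)=-B$, and $K(t)\leq m_0\min\{e^{At},e^{-Bt}\}$.
\item[(b)] If $\lambda>N-2$, then $m$ is increasing on $[0,1)$, and $1-m_0/m(\rho)\leq C\rho^2$ there.
\end{enumerate}
\end{lemma}

\begin{lemma}\label{asym}
Every profile is continuous and has the following properties, in which the constants $c_\pm>0$ and $j_\pm\in\{0,1\}$ do not depend on the profile.
\begin{enumerate}
\item[(a)] Let $t\to-\infty$. If $aB>A$, then $e^{-At}u(t)\to m_0\int e^{-Ay}f(y)\,dy<\infty$, and $f/u\to0$ exponentially. If $aB\leq A$, then $bA>B$ and $u\sim c_-|t|^{j_-}f$.
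\item[(b)] Let $t\to+\infty$. If $aA>B$, then $e^{Bt}u(t)\to m_0\int e^{By}f(y)\,dy<\infty$, and $f/u\to0$ exponentially. If $aA\leq B$, then $bB>A$ and $u\sim c_+t^{j_+}f$.
\item[(c)] Let $\gamma_-=\min\{A,aB\}$ and $\gamma_+=\min\{B,aA\}$. Then $|t|^{-j_\pm}e^{\gamma_\pm|t|}u(t)$ has a positive, finite limit as $t\to\pm\infty$, and $e^{-\gamma_-t}u(t)$ is strictly decreasing.
\item[(d)] If $\lambda\leq N-2$, then $u\in C^1$, $-\gamma_+<u'/u<\gamma_-$, and $u'/u\to\mp\gamma_\pm$ as $t\to\pm\infty$.
\end{enumerate}
\end{lemma}

We prove Theorem \ref{mainline} by the sliding method (cf.\ \cite{BeNi}). In Sections \ref{sec:concave} and \ref{sec:singular} we put
$$
(f_2,g_2)=\big(f_0(\cdot-\tau),\,g_0(\cdot-\tau)\big)
$$
and suppose, for a contradiction, that $(f_2,g_2)\neq(f_1,g_1)$ for every $\tau\in\R$. If $f_2=cf_1$, then \eqref{eq:line} gives $g_2=c^bg_1$ and $c=c^{ab}$, so $c=1$. Our assumption therefore means that
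\begin{equation}\label{eq:contra}
\text{neither $f_2/f_1$ nor $g_2/g_1$ is constant, for any $\tau\in\R$.}
\end{equation}

\section{Uniqueness on the line for $\lambda\leq N-2$}\label{sec:concave}

We begin with the easier range, where the plan of the proof can be seen without the new comparison principle. For $\alpha=\beta=0$ the result of this section is due to Lu \cite{Lu}, who uses a spectral argument instead of sliding.

We need a classical property of log-concave kernels \cite{Ka}. Let $\phi>0$, and let $\xi$ be real with $K*(\phi+\phi|\xi|)$ finite. Since $\log K$ is Lipschitz, the convolutions below are $C^1$, and symmetrizing a double integral gives
\begin{multline}\label{eq:mlr}
(K*\phi)(t)^2\,\Big(\frac{K*(\phi\xi)}{K*\phi}\Big)'(t)\\
=\iint_{y<z}\big(\ell(t-z)-\ell(t-y)\big)\big(\xi(z)-\xi(y)\big)K(t-y)K(t-z)\phi(y)\phi(z)\,dy\,dz\,.
\end{multline}
If $\xi$ is non-decreasing, this is non-negative. If $\xi$ is also non-constant, it is positive, because both differences are positive when $-y$ and $z$ are large.

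The functions $h_f=\log(f_2/f_1)$ and $h_g=\log(g_2/g_1)$ are bounded and $C^1$ by Lemma \ref{asym}. For $T>0$ let
$$
I_-=(-\infty,\min\{0,\tau\}-T]\,,\qquad I_+=[\max\{0,\tau\}+T,\infty)\,,
$$
and let $I_0$ be the closed interval between them.

\begin{lemma}\label{ends}
There is a $T$, independent of $\tau$, such that if $h_f$ and $h_g$ are non-decreasing on $I_0$, then they are non-decreasing on $\R$.
\end{lemma}

\begin{proof}
Let $D_f^\pm=\sup\{h_f(x)-h_f(y):\ x\leq y,\ x,y\in I_\pm\}$, and define $D_g^\pm$ likewise. Put
$$
k_-(x)=\max_{y\in I_-,\,y\geq x}\big(h_f(x)-h_f(y)\big)\,,\qquad k_+(y)=\max_{x\in I_+,\,x\leq y}\big(h_f(x)-h_f(y)\big)
$$
on $I_-$ and $I_+$, respectively, and extend these functions by zero. Then $0\leq k_\pm\leq D_f^\pm\one_{I_\pm}$, and $h_f-k_-+k_+$ is non-decreasing on $\R$. By \eqref{eq:mlr}, the quotient $K*(f_2e^{-k_-})/K*(f_1e^{-k_+})$ is non-decreasing.

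Let $P_i(t,E)=u_i(t)^{-1}\int_EK(t-y)f_i(y)\,dy$, which is a probability measure in $E$. By Jensen's inequality,
$$
0\leq\log\frac{u_2}{K*(f_2e^{-k_-})}\leq D_f^-P_2(\cdot,I_-)\,,\qquad
0\leq\log\frac{u_1}{K*(f_1e^{-k_+})}\leq D_f^+P_1(\cdot,I_+)\,.
$$
Since $h_g=b\log(u_2/u_1)$, we obtain, componentwise,
$$
\begin{pmatrix}D_g^-\\ D_g^+\end{pmatrix}\leq b\,M\begin{pmatrix}D_f^-\\ D_f^+\end{pmatrix},\qquad
M=\begin{pmatrix}\sup_{I_-}P_2(\cdot,I_-)&\sup_{I_-}P_1(\cdot,I_+)\\ \sup_{I_+}P_2(\cdot,I_-)&\sup_{I_+}P_1(\cdot,I_+)\end{pmatrix}.
$$
Dually, $D_f\leq aM'D_g$ with a matrix $M'$. All entries of $M$ and $M'$ lie in $[0,1]$.

For $i=0,1$, Lemmas \ref{kernel}(a) and \ref{asym}(c) give
$$
P_i(t,E)\leq C\int_Ee^{-Ay}f_i\,dy\quad(t\leq0)\,,\qquad P_i(t,E)\leq C\int_Ee^{By}f_i\,dy\quad(t\geq0)\,.
$$
Also $P_2(t,E)=P_0(t-\tau,E-\tau)$. Hence the off-diagonal entries of $M$ tend to zero as $T\to\infty$, uniformly in $\tau$. So does the first diagonal entry if $aB>A$, and the second if $aA>B$. When one of these two conditions fails, its dual holds. Thus $M'M\to0$, and for large $T$ the inequality $D_f\leq ab\,M'MD_f$ forces $D_f=D_g=0$.
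\end{proof}

\begin{proof}[Proof of Theorem \ref{mainline} for $\lambda\leq N-2$]
Let $\Sigma$ be the closed set of those $\tau$ for which $h_f'\geq0$ and $h_g'\geq0$ on $\R$. If $\tau\in\Sigma$, both derivatives are positive everywhere by \eqref{eq:contra} and \eqref{eq:mlr}. They remain positive on $I_0$ for nearby $\tau$, so $\Sigma$ is open by Lemma \ref{ends}.

Next,
$$
b^{-1}h_g'(t)=\frac{u_0'}{u_0}(t-\tau)-\frac{u_1'}{u_1}(t)\,.
$$
Let $\tau\to+\infty$ and use Lemma \ref{asym}(d). On $[-T,\tau/2]$ the first quotient tends uniformly to $\gamma_-$, while the second stays below a smaller constant. On $[\tau/2,\tau+T]$ the second tends uniformly to $-\gamma_+$, while the first stays above a larger constant. So $h_g'>0$ on $I_0$ for large $\tau$, and dually $h_f'>0$. By Lemma \ref{ends}, $\Sigma$ is not empty, and hence $\Sigma=\R$. But $h_g'(0)<0$ when $-\tau$ is large, a contradiction.
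\end{proof}

\section{Uniqueness on the line for $\lambda>N-2$}\label{sec:singular}

Now \eqref{eq:mlr} is no longer available. In Subsection \ref{sec:strategy} we introduce a different order and reduce the theorem to two propositions, which are proved in Subsections \ref{sec:comparison} and \ref{sec:left}.

\subsection{Strategy of the proof}\label{sec:strategy}

\emph{Step 1.} For $i=0,1,2$ let
$$
\kappa_{f_i}(t)=\frac{f_i(t)^p}{\int_{-\infty}^tf_i^p}\,,\qquad \kappa_{g_i}(t)=\frac{g_i(t)^r}{\int_{-\infty}^tg_i^r}\,,
$$
and put
$$
d_f=\frac{\kappa_{f_1}}{\kappa_{f_2}}-1\,,\qquad d_g=\frac{\kappa_{g_1}}{\kappa_{g_2}}-1\,.
$$
The inequality $d_f\leq0$ says that $\int_{-\infty}^tf_2^p\big/\int_{-\infty}^tf_1^p$ is non-decreasing. In statistics this is called the reversed hazard rate order \cite{ShSh}.

Since $g_i^r=u_i^{r'}$, Lemma \ref{asym}(c) shows that for $i=0,1$ and $t_+=\max\{t,0\}$,
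\begin{equation}\label{eq:kappa}
\kappa_{g_i}(t)<\kappa_{g_i}(-\infty)=r'\gamma_-\,,\qquad \kappa_{g_i}(t)\asymp\big((1+t_+)^{j_+}e^{-\gamma_+t_+}\big)^{r'}\qquad\text{on }\R\,.
\end{equation}
It also shows that $d_g$ is bounded for each $\tau$ and extends to a continuous function of $(t,\tau)\in(-\infty,+\infty]\times\R$. The same holds for $d_f$.

\emph{Step 2.} The central point is that this order obeys a strong maximum principle. This is where we use that $(f_1,g_1)$ is optimal.

\begin{proposition}\label{strict}
If $d_f\leq0$ and $d_g\leq0$ on $\R$, then $d_f<0$ and $d_g<0$ on $(-\infty,+\infty]$.
\end{proposition}

At $-\infty$ both functions vanish, and we need a substitute for strictness.

\begin{proposition}\label{left}
For every $\tau_0\in\R$ there is a $T\geq1$ with the following property. If $\tau\geq\tau_0$ and $d_f,d_g\leq0$ on $[-T,\infty)$, then $d_f,d_g\leq0$ on $\R$.
\end{proposition}

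\emph{Step 3.} We deduce Theorem \ref{mainline}. Let $\Sigma$ be the closed set of those $\tau$ for which $d_f,d_g\leq0$ on $\R$. The two propositions and the compactness of $[-T,+\infty]$ show that $\Sigma$ is open.

To see that $\Sigma$ is not empty, take the $T$ belonging to $\tau_0=0$. By \eqref{eq:kappa}, $\sup_{t\geq-T}\kappa_{g_1}(t)<r'\gamma_-$, while $\kappa_{g_0}(t-\tau)\to r'\gamma_-$ as $\tau\to\infty$, uniformly for $t\leq\tau/2$. For $t\geq\tau/2$ we have $\tau/2\leq t-(t-\tau)_+\leq\tau$, and so
$$
\frac{\kappa_{g_1}(t)}{\kappa_{g_0}(t-\tau)}\leq C\big((1+\tau)^{j_+}e^{-\gamma_+\tau/2}\big)^{r'}.
$$
Thus $d_g<0$ on $[-T,\infty)$ for large $\tau$, and dually $d_f<0$ there. By Proposition \ref{left} such $\tau$ belong to $\Sigma$.

Hence $\Sigma=\R$. On the other hand, $d_g(0)\to+\infty$ as $\tau\to-\infty$ by \eqref{eq:kappa}. This contradiction proves the theorem.

\subsection{Proof of Proposition \ref{strict}}\label{sec:comparison}

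The property of the kernel that replaces log-concavity is the following. For any profile,
\begin{equation}\label{eq:mono}
x\mapsto\frac{K(x-y)}{u(x)}=e^{-Ay}\,\frac{m(e^{x-y})}{U(x)}\quad\text{is strictly increasing on }(-\infty,y)\,,
\end{equation}
by Lemma \ref{kernel}(b). Dually, $y\mapsto K(x-y)/v(y)$ is strictly increasing on $(-\infty,x)$.

We first derive three inequalities that hold whatever the signs of $d_f$ and $d_g$. Let $\delta_f$ and $\delta_g$ be the positive parts of these functions. Fix $t\in\R$ and normalize
$$
\phi_i=\frac{f_i}{\|f_i\|_{L^p(-\infty,t)}}\,,\qquad \psi_i=\frac{g_i}{\|g_i\|_{L^r(-\infty,t)}}\,,\qquad \Delta=\phi_2-\phi_1\,.
$$
A superscript $-$ or $+$ denotes multiplication by the characteristic function of $(-\infty,t)$ or $(t,\infty)$. By \eqref{eq:line},
$$
K*\phi_i=\Lambda_i\,\psi_i^{r-1}\qquad\text{with}\qquad\Lambda_i=J(\phi_i,\psi_i^-)\,.
$$

The functions $\phi_2^-+\phi_1^+$ and $\psi_2^-+\psi_1^+$ have the same norms as $\phi_1$ and $\psi_1$. Optimality therefore gives
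$$
J(\phi_2^-+\phi_1^+,\psi_2^-+\psi_1^+)\leq J(\phi_1,\psi_1)\,.
$$
Since $\phi_2^-+\phi_1^+=\phi_2-\Delta^+=\phi_1+\Delta^-$, this is the same as
$$
\Lambda_1-\Lambda_2\geq J(\Delta^-,\psi_1^+)-J(\Delta^+,\psi_2^-)\,.
$$
Moreover, $\psi_i(t)^r=\kappa_{g_i}(t)$, so that
$$
\Lambda_2-\Lambda_1(1+d_g(t))^{1/r'}=\psi_2(t)^{1-r}\,(K*\Delta)(t)\,.
$$
Adding the last two relations, we arrive at
\begin{equation}\label{eq:key}
\Lambda_1\Big(1-(1+d_g(t))^{1/r'}\Big)\geq\int_\R W(y)\Delta(y)\,dy\,,
\end{equation}
where $W\in L^1(\R)$ is given by
$$
W(y)=\psi_2(t)^{1-r}K(t-y)+
\begin{cases}
\displaystyle\int_t^\infty\psi_1(x)K(x-y)\,dx&\text{if }y<t\,,\\[2ex]
\displaystyle-\int_{-\infty}^t\psi_2(x)K(x-y)\,dx&\text{if }y>t\,.
\end{cases}
$$

\emph{The region $y>t$.} Let $R(x,y)=K(x-y)\psi_2(x)^{1-r}$. By the normalization of $\psi_2$ and \eqref{eq:mono},
\begin{equation}\label{eq:W}
W(y)=\int_{-\infty}^t\big(R(t,y)-R(x,y)\big)\psi_2(x)^r\,dx>0\,.
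\end{equation}
We have $\phi_i(y)^p=\kappa_{f_i}(y)\exp\int_t^y\kappa_{f_i}$. Hence $p\log(\phi_1/\phi_2)(y)\leq\delta_f(y)+\int_t^y\kappa_{f_2}\delta_f$, and therefore
\begin{equation}\label{eq:outer}
\Delta(y)\geq-\frac1p\,\phi_1(y)\Big(\delta_f(y)+\int_t^y\kappa_{f_2}\delta_f\Big)\,.
\end{equation}

\emph{The region $y<t$.} Here $H=W\phi_2^{1-p}$ is positive, continuous and, by the dual of \eqref{eq:mono}, increasing. Put $H_0=H-H(-\infty)$. For $z<t$ let
$$
n_i(z)=\int_{-\infty}^z\phi_i^p=\exp\Big(-\int_z^t\kappa_{f_i}\Big)\,.
$$
Since $n_2$ increases and $n_2\kappa_{f_2}=\phi_2^p$,
$$
\int_z^t(\phi_2^p-\phi_1^p)=n_1(z)-n_2(z)\geq-n_2(z)\int_z^t\kappa_{f_2}\delta_f\geq-\int_z^t\phi_2^p\,\delta_f\,.
$$
We integrate this against $dH(z)$. Using also the concavity of the $p$-th root and the identity $\int_{-\infty}^t(\phi_2^p-\phi_1^p)=0$, we find
\begin{equation}\label{eq:inner}
p\int_{-\infty}^tW\Delta\geq\int_{-\infty}^tH(\phi_2^p-\phi_1^p)=\int_{-\infty}^tH_0(\phi_2^p-\phi_1^p)\geq-\int_{-\infty}^tH_0\,\phi_2^p\,\delta_f\,.
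\end{equation}
All integrals converge absolutely, because $H\phi_2^p=W\phi_2$ is integrable and $\phi_1/\phi_2$ and $\delta_f$ are bounded. The first inequality is strict unless $\Delta$ vanishes on $(-\infty,t)$.

Now assume $\delta_f=\delta_g=0$. Then both regions contribute non-negatively to the right side of \eqref{eq:key}. One of them contributes positively, since $\Delta\not\equiv0$ by \eqref{eq:contra}. So $d_g(t)<0$, and dually $d_f(t)<0$.

It remains to treat $t=+\infty$. We keep the notation, so that $\phi_i$ and $\psi_i$ are now normalized on $\R$, and $\Lambda_2\leq\Lambda_1$ by optimality. Thus
$$
(1+d_g(+\infty))^{1/r'}=\lim_{x\to\infty}\frac{\psi_1(x)^{r-1}}{\psi_2(x)^{r-1}}\leq\lim_{x\to\infty}\frac{K*\phi_1(x)}{K*\phi_2(x)}\,.
$$
If $aA>B$, the last limit is $\int e^{By}\phi_1\big/\int e^{By}\phi_2$ by Lemma \ref{asym}(b). The function $e^{By}\phi_2^{1-p}$ is a multiple of $1/V_2$ and hence increasing. So the proof of \eqref{eq:inner} applies with $t=+\infty$ and $W=e^{By}$, and it gives $\int e^{By}\Delta>0$. We conclude that $d_g(+\infty)<0$.

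If $aA\leq B$, then $bB>A$, so $d_f(+\infty)<0$ by the dual of what we just proved. By Lemma \ref{asym}(b) the last limit now equals $\lim\phi_1/\phi_2=(1+d_f(+\infty))^{1/p}<1$. Hence $d_g(+\infty)<0$ in both cases, and dually $d_f(+\infty)<0$.
\qed

\subsection{Proof of Proposition \ref{left}}\label{sec:left}

In this subsection $t\leq-1$ and $\tau\geq\tau_0$. Constants do not depend on $t$, $\tau$ or the number $D\geq0$ below. We claim that for $j\in\{0,2\}$,
\begin{equation}\label{eq:claim}
\delta_f(y)\leq D\,|y|^j\,\one_{\{y\leq-1\}}\ \text{ on }\R
\qquad\Longrightarrow\qquad
\delta_g(t)\leq CD\,|t|^{j+2}\,\frac{f_1(t)}{u_1(t)}\,.
\end{equation}

The claim implies the proposition. Indeed, by duality we may assume $bA>B$. Then $g_1/v_1$ decays exponentially at $-\infty$, while $f_1/u_1$ is bounded. Suppose that $\delta_f$ and $\delta_g$ vanish on $[-T,\infty)$, and let $D=\sup\delta_f<\infty$. The claim with $j=0$ gives $\delta_g(t)\leq CDt^2$. Its dual with $j=2$ then gives
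$$
D\leq CD\,\sup_{t\leq-T}\,t^4g_1(t)/v_1(t)\,.
$$
For large $T$ this forces $D=0$, and then also $\delta_g=0$.

We turn to the proof of \eqref{eq:claim}. By \eqref{eq:kappa} and its dual, $\kappa_{f_i}\asymp1$ and $\kappa_{g_i}\asymp1$ on $(-\infty,0]$ for $i=1,2$. Consequently,
$$
\phi_i(t)\asymp1\,,\qquad\psi_i(t)\asymp1\,,\qquad\Lambda_1\asymp K*\phi_1(t)\asymp\frac{u_1(t)}{f_1(t)}\,.
$$
Also $\delta_g(t)\leq C$, and $\phi_2^p=n_2\kappa_{f_2}\leq C$ on $(-\infty,t]$. Inserting \eqref{eq:outer} and \eqref{eq:inner} into \eqref{eq:key}, we get
\begin{equation}\label{eq:two}
\frac{u_1(t)}{f_1(t)}\,\delta_g(t)\leq CD\,\Big(|t|^{j+1}\int_t^\infty W\phi_1\,dy+\int_{-\infty}^tH_0\,\phi_2^{p-1}\,|y|^j\,dy\Big)\,.
\end{equation}

Let $\epsilon_U=1-U_2(t)/U_2(-\infty)$, which equals $1$ if $U_2$ is unbounded, and define $\epsilon_V$ dually. We have
\begin{equation}\label{eq:eps}
\epsilon_U\leq C\,|t|\,f_1(t)/u_1(t)\,.
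\end{equation}
Indeed, if $aB\leq A$, then $|t|f_1/u_1$ is bounded below by Lemma \ref{asym}(a). If $aB>A$, then $U_2(-\infty)=m_0\int e^{-Ay}f_2$, while $U_2(t)\geq m_0\int_t^\infty e^{-Ay}f_2$ by Lemma \ref{kernel}(b). Hence
$$
\epsilon_U\leq\frac{\int_{-\infty}^{t-\tau_0}e^{-Ay}f_0\,dy}{\int_\R e^{-Ay}f_0\,dy}\leq Ce^{-At}f_1(t)\leq C\,\frac{f_1(t)}{u_1(t)}\,.
$$
Here we used that $f_0\asymp f_1\asymp|y|^ke^{\gamma y}$ near $-\infty$ for some $k\geq0$ and $\gamma>A$.

Since $V_1$ decreases, $\phi_1(y)\leq Ce^{aB(y-t)}$ for $y>t$. By \eqref{eq:ab} and $\lambda>N-2$ we have $aB<A+2$, so $\int_0^\infty K(-z)e^{(aB-2)z}\,dz$ is finite. Together with \eqref{eq:eps} this gives the first of the following two bounds, and the second is its dual:
\begin{align}
\int_t^\infty K(t-y)\big(\epsilon_U+e^{2(t-y)}\big)\phi_1(y)\,dy&\leq C|t|\,,\label{eq:q1}\\
\int_t^\infty K(x-t)\big(\epsilon_V+e^{2(t-x)}\big)\psi_1(x)\,dx&\leq C|t|\,.\label{eq:q2}
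\end{align}

For $x\leq t<y$, Lemma \ref{kernel}(b) yields
\begin{equation}\label{eq:osc}
1-\frac{R(-\infty,y)}{R(x,y)}=1-\frac{m_0}{m(e^{x-y})}\,\frac{U_2(x)}{U_2(-\infty)}\leq\epsilon_U+Ce^{2(t-y)}\,.
\end{equation}
By \eqref{eq:W}, $W(y)\leq R(t,y)-R(-\infty,y)$ for $y>t$. So \eqref{eq:osc} and \eqref{eq:q1} bound the first integral in \eqref{eq:two} by $C|t|$.

For $y<t$, the definition of $H_0$ and the dual of \eqref{eq:osc} give
$$
H_0(y)\phi_2(y)^{p-1}\leq CK(t-y)+C\int_t^\infty K(x-y)\big(\epsilon_V+e^{2(t-x)}\big)\psi_1(x)\,dx\,.
$$
Since $|y|\leq|t|(1+t-y)$, Lemma \ref{kernel} shows that
$$
\int_{-\infty}^tK(x-y)|y|^j\,dy\leq C|t|^je^{-B(x-t)}\qquad\text{for }x\geq t\,.
$$
It also shows that $e^{-B(x-t)}\leq CK(x-t)$. By \eqref{eq:q2}, the second integral in \eqref{eq:two} is at most $C|t|^{j+1}$. This proves \eqref{eq:claim}.
\qed

\section{Non-degeneracy}\label{sec:nondeg}

In this section we prove Theorem \ref{nondeg}. It suffices to consider real solutions. Put
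$$
P\xi=\frac{\T(F\xi)}{\T F}\,,\qquad P^*\eta=\frac{\T^*(G\eta)}{\T^*G}\,.
$$
By \eqref{eq:el} and Jensen's inequality, these are mutually adjoint contractions between $L^2(F^pdx)$ and $L^2(G^rdx)$. They preserve constants, and hence integrals. System \eqref{eq:lin} reads
$$
\eta=bP\xi\,,\qquad\xi=aP^*\eta\,.
$$
On radial functions $P\xi=K*(f\xi)/u$, where $(f,g)$ is the optimal profile of $(F,G)$. Up to a common factor, the two measures become $d\nu=f^pdt$ and $d\mu=g^rdt$. Both have total mass $J(f,g)$.

\subsection{The symmetry modes}

We have $f'\leq aBf$ in the sense of distributions, and $f$ is bounded and integrable. So $f$ has bounded variation and $u'=K*f'\in L^1$. Hence $g$, and dually $f$, are locally absolutely continuous, and $(\xi_0,\eta_0)=(f'/f,g'/g)$ solves \eqref{eq:lin}. This is the first pair in Theorem \ref{nondeg}.

Let us check that it is bounded. We know that $\xi_0\leq aB$, and $\int_t^{t+1}\xi_0$ is bounded by Lemma \ref{asym}. Thus $\sup_t\int_t^{t+1}|\xi_0|<\infty$. The probability density $y\mapsto K(t-y)f(y)/u(t)$ is at most $CK(t-y)$ for $|t-y|\leq1$. On each unit interval outside this set it is comparable to its own average. Therefore
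$$
|\eta_0|\leq C+C\,(K\one_{[-1,1]})*|\xi_0|\,,
$$
and dually. Since $K\in L^\theta$ with $\theta>1$, finitely many applications of Young's inequality on unit intervals show that $\xi_0$ and $\eta_0$ are bounded.

If $\alpha=\beta=0$, then $F$ and $G$ are smooth \cite{Ha}, so $\nabla F/F$ and $\nabla G/G$ are bounded as well. They solve \eqref{eq:lin} by differentiation of \eqref{eq:el}.

\subsection{Radial solutions}

Let $L_0^2$ denote the functions of mean zero, and let $S=ab\,P^*P$. For bounded $\xi\in L_0^2(\nu)$, the quotient $\|u(1+\epsilon P\xi)\|_{r'}/\|f(1+\epsilon\xi)\|_p$ is maximal at $\epsilon=0$. Expanding to second order gives $(r'-1)\|P\xi\|^2\leq(p-1)\|\xi\|^2$. By density,
\begin{equation}\label{eq:secvar}
S\leq1\qquad\text{on }L^2_0(\nu)\,.
\end{equation}
Radial solutions of \eqref{eq:lin} correspond to elements of $E=\ker(1-S)$. Since $ab\neq1$, we have $E\subset L^2_0(\nu)$. We know that $0\neq\xi_0\in E$, and we have to show that $\dim E=1$.

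\emph{The case $\lambda>N-2$.} Let $\mathcal A\zeta(z)=z^{-1}\int_0^z\zeta$ be Hardy's operator on $L^2(0,1)$. Computing kernels, one finds that $(1-\mathcal A)(1-\mathcal A^*)=1$ and that $(1-\mathcal A^*)(1-\mathcal A)$ is the projection onto $L_0^2$ (cf.\ \cite{BHS}). Taking the normalized distribution function of $\nu$ as the variable $z$, we see that
$$
\mathcal H_\nu\zeta(t)=\zeta(t)-\int_t^\infty\zeta\,\kappa_f\,dy
$$
defines an isometry of $L^2(\nu)$ onto $L_0^2(\nu)$. Define $\mathcal H_\mu$ dually and let $Q=\mathcal H_\mu^*P\mathcal H_\nu$. Then $ab\,Q^*Q$ is unitarily equivalent to the restriction of $S$ to $L_0^2(\nu)$.

For bounded, compactly supported $\zeta_1$ and $\zeta_2$, Fubini's theorem gives
$$
\langle\zeta_2,Q\zeta_1\rangle=J(f\mathcal H_\nu\zeta_1,g\mathcal H_\mu\zeta_2)=\iint\zeta_2(x)\,q(x,y)\,\zeta_1(y)\,dx\,dy\,,
$$
where
\begin{align*}
q(x,y)&=\kappa_g(x)\int_{-\infty}^x\big(\Theta_y(x)-\Theta_y(z)\big)\,d\mu(z)\,,\\
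\Theta_y(x)&=\frac1{u(x)}\Big(f(y)K(x-y)+\kappa_f(y)\int_y^\infty K(x-z)f(z)\,dz\Big)-\kappa_f(y)\,.
\end{align*}
By \eqref{eq:mono}, $\Theta_y$ is strictly increasing on $(-\infty,y)$. Thus $q(x,y)>0$ for $x<y$. The dual formula for $q$ gives $q(x,y)>0$ for $x>y$. So $Q^*Q$ is positivity improving. By \eqref{eq:secvar} its norm is the eigenvalue $1/(ab)$, which is simple by the Perron-Frobenius theorem \cite[Thm.~XIII.43]{ReSi}.

\emph{The case $\lambda\leq N-2$.} Let $0\neq\xi\in E$. Since $|K'|\leq CK$, we have $\xi\in C^1$ and $|\xi'|\leq CP^*|P\xi|\in L^2(\nu)$. By Lemma \ref{asym}, the tails of $\nu$ are bounded by a constant times its density. Hence Hardy's inequality
$$
\int|\zeta-\zeta(0)|^2\,d\nu\leq C\int|\zeta'|^2\,d\nu
$$
holds, and $|\xi'|$ has a primitive $\zeta\in L_0^2(\nu)$.

Suppose that $\xi$ is not monotone. Then both $\zeta+\xi$ and $\zeta-\xi$ are non-decreasing and non-constant. By \eqref{eq:mlr} and its dual, $(S\zeta)'>|\xi'|=\zeta'$. So $S\zeta-\zeta$ is strictly increasing, and Chebyshev's integral inequality gives $\langle\zeta,S\zeta-\zeta\rangle>0$. This contradicts \eqref{eq:secvar}.

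Thus $\xi$ is monotone and non-constant, and $\xi'=(S\xi)'$ has no zero by \eqref{eq:mlr}. The functional $\xi\mapsto\xi'(0)$ is therefore injective on $E$.

\subsection{Non-radial solutions}

We use the familiar reflection argument. Fix a unit vector $\omega$, let $\Pi=\{x\cdot\omega>0\}$, and let $\bar y$ be the reflection of $y$ in $\partial\Pi$. The odd part of a solution of \eqref{eq:lin} is again a solution. On odd functions, $P$ acts as the operator $P_\omega$ on $\Pi$ obtained by replacing $|x-y|^{-\lambda}$ with
$$
k(x,y)=|x-y|^{-\lambda}-|x-\bar y|^{-\lambda}>0\,.
$$
Let $S_\omega=ab\,P_\omega^*P_\omega$.

Regard $U$ and $V$ as radial functions on $\R^N$. Then $U=|x|^{-\lambda}*w$ with $w=|x|^{-\alpha}F=|x|^{-\alpha p'}V^a$. Writing $w$ as a superposition of characteristic functions of centered balls and using Tonelli's theorem, we get
$$
-\partial_\omega U(x)=\int_\Pi k(x,y)\,(-\partial_\omega w)(y)\,dy>0\qquad\text{for a.e.\ }x\in\Pi\,,
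$$
and dually. Put $\xi_\omega=-a\,\partial_\omega V/V$ and $\eta_\omega=-b\,\partial_\omega U/U$, which are positive on $\Pi$. Since $-\partial_\omega w=w\,(\xi_\omega+\alpha p'\,x\cdot\omega/|x|^2)$, we have $\eta_\omega\geq bP_\omega\xi_\omega$, strictly if $\alpha>0$. Together with the dual inequality this gives $S_\omega\xi_\omega\leq\xi_\omega$, strictly if $\alpha+\beta>0$.

Now let $\xi=S_\omega\xi\in L^2(\Pi,F^pdx)$. By the Schwarz inequality, $\xi^2\leq(S_\omega\xi_\omega)\,S_\omega(\xi^2/\xi_\omega)$. Therefore
$$
\int_\Pi\xi^2F^p\leq\int_\Pi\xi_\omega\,S_\omega(\xi^2/\xi_\omega)\,F^p=\int_\Pi\xi^2\,\frac{S_\omega\xi_\omega}{\xi_\omega}\,F^p\leq\int_\Pi\xi^2F^p\,.
$$
If $\alpha+\beta>0$, this forces $\xi=0$. So every solution of \eqref{eq:lin} is even under all reflections, and hence radial.

If $\alpha=\beta=0$, equality in the Schwarz inequality makes $\xi$ a multiple of $\xi_\omega=-\partial_\omega F/F$. A solution whose first component is orthogonal to all $\partial_jF/F$ thus has no odd part for any $\omega$, and is radial. In view of the preceding subsection, Theorem \ref{nondeg} follows.
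\qed

\appendix

\section{Reduction of Theorem \ref{main} to Theorem \ref{mainline}}\label{sec:equiv}

We use two published results, both valid under \eqref{eq:par}.
\begin{enumerate}
\item[(i)] Inequality \eqref{eq:hls} has an optimizing pair \cite[Thms.~2.3 and 5.1]{Li}.
\item[(ii)] The two components of any solution of \eqref{eq:el} are radial and strictly decreasing about a common point. If $\alpha=\beta=0$ they are smooth \cite[Thm.~1.1]{Ha}, and otherwise the point is the origin \cite{On}.
\end{enumerate}

Given a solution centered at the origin, put
$$
f(t)=e^{Nt/p}F(e^t)\,,\qquad g(t)=e^{Nt/r}G(e^t)\,.
$$
In polar coordinates \eqref{eq:el} becomes \eqref{eq:line}, and the dilations in \eqref{eq:orbit} become translations. The number $U(t)$ is the value at $|x|=e^t$ of $|x|^{-\lambda}*(|x|^{-\alpha}F)$. As a convolution of strictly decreasing radial functions, this is strictly decreasing, and so is $V$. Thus $(f,g)$ is a profile.

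If $(F,G)$ is an optimizing pair, so is $(|F|,|G|)$. Equality in H\"older's inequality shows that $\T|F|$ and $\T^*|G|$ are multiples of $|G|^{r-1}$ and $|F|^{p-1}$. In particular, $|F|$ and $|G|$ are positive. Since $ab\neq1$, suitable multiples of them solve \eqref{eq:el}. Equality in the triangle inequality shows that $F$ and $G$ have constant phases.

By (i) and (ii) we therefore obtain a radial solution $(F_*,G_*)$ which is an optimizer. Its profile is optimal, because on radial functions the quotient of the two sides of \eqref{eq:hls} is a fixed multiple of $|J(f,\overline g)|/(\|f\|_p\|g\|_r)$. By (ii) and Theorem \ref{mainline}, every solution has the form \eqref{eq:orbit}. The converse statements follow from the invariance of \eqref{eq:hls} and \eqref{eq:el}.

\begin{proof}[Proof of Lemma \ref{kernel}]
The continuity, the lower bound and the asymptotics follow from the definition of $m$ and from $m(1/\rho)=\rho^\lambda m(\rho)$. By Jensen's inequality on the sphere, $m^\theta$ is integrable near $\rho=1$ if $1\leq\theta<N/\lambda$.

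Let $s=(N-\lambda)/2$. The classical expansion of the spherical mean of $|x|^{-\lambda}$ is
$$
m(\rho)=m_0\ {}_2F_1\big(1-s,\tfrac\lambda2;\tfrac N2;\rho^2\big)\,,\qquad 0\leq\rho<1\,.
$$
If $s<1$, all coefficients of this series are positive, which gives (b).

For (a) we use the same factorization as \cite{Lu}. Let $\chi(z)=e^{-\lambda z/2}(1-e^{-2z})^{s-1}\one_{\{z>0\}}$. Euler's integral for ${}_2F_1$, with integration variable $e^{-2z}$, gives
$$
e^{\lambda t/2}m(e^t)=c\int_\R\chi(z)\chi(z-t)\,dz
$$
for $t<0$. Both sides are even and, for $s\geq1$, continuous, so the identity holds for all $t$. For $s\geq1$ the function $\chi$ is log-concave, and convolution preserves log-concavity.
\end{proof}

\section{The behavior of profiles at infinity}\label{sec:asym}

Here we prove Lemma \ref{asym}. Asymptotics of this kind appear in \cite{LLM,On,Lu}; we derive the form in which we have used them.

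Since $U$ decreases, $u(t)\leq e^A\|u\|_{L^{r'}(t-1,t)}$. So $u$, and dually $v$, are bounded and tend to zero at $\pm\infty$. They are continuous by \eqref{eq:line}.

Let $\bar u(T)=\sup_{|t|\geq T}u(t)$. Splitting each convolution in \eqref{eq:line} at distance $L\geq0$, we get
$$
\bar u(T+2L)\leq C\,\bar u(T)^{ab}+Ce^{-cL}\,.
$$
Fix $1<\vartheta<ab$ and put $\epsilon_n=\epsilon_0^{\vartheta^n}$ with $\epsilon_0$ small. If $\bar u(T_n)\leq\epsilon_n$, then $\bar u(T_{n+1})\leq\epsilon_{n+1}$ for $T_{n+1}=T_n+C_1\log(1/\epsilon_n)$, with a fixed, large $C_1$. Since $T_n\leq C\vartheta^n$, the function $u$ decays exponentially, and dually so does $v$.

Let $\gamma_u\in(0,A]$ be the supremum of all $\gamma$ with $u=O(e^{\gamma t})$ at $-\infty$, and define $\gamma_v$ dually. If $0<\gamma<\min\{A,a\gamma_v\}$, then $f\leq Ce^{\gamma t}$ on $\R$ and $\int Ke^{-\gamma t}\,dt<\infty$, so $u\leq Ce^{\gamma t}$. Hence
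$$
\gamma_u\geq\min\{A,a\gamma_v\}\,,\qquad\gamma_v\geq\min\{B,b\gamma_u\}\,.
$$
Because $ab>1$, it follows that $\gamma_v\geq\min\{B,bA\}$.

We now use the identity
\begin{equation}\label{eq:U}
e^{-At}u(t)=\int_\R m(e^{t-y})\,e^{-Ay}f(y)\,dy\,.
\end{equation}
If $aB>A$, then $a\gamma_v>A$, so $f\leq Ce^{(A+\epsilon)t}$ for some $\epsilon>0$. The region $|t-y|\leq1$ contributes $O(e^{\epsilon t})$ to \eqref{eq:U}, and dominated convergence applies to the rest. This proves the first half of (a), and we set $j_-=0$ in this case.

If $aB\leq A$, then $bA\geq abB>B$. By the dual of the first half, $e^{-aBt}f(t)$ is bounded and has a positive limit at $-\infty$. For $aB<A$, dominated convergence gives $u/f\to\int K(y)e^{-aBy}\,dy$. For $aB=A$, the function $m(e^z)-m_0\one_{\{z<0\}}$ is integrable, so \eqref{eq:U} gives $u\sim m_0|t|f$. This proves (a). The proof of (b) is the same after the reflection $t\mapsto-t$, which interchanges $A$ and $B$.

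The limits in (c) follow from (a), (b) and their duals. Both $e^{-At}u$ and $e^{-aBt}f$ are strictly decreasing. If $aB<A$, then so is $e^{-aBt}u=(e^{-aBt}K)*(e^{-aBt}f)$. This completes (c).

Finally, let $\lambda\leq N-2$. From $u'=(\ell K)*f$ we get $-B<u'/u<A$, and dually $-A<v'/v<B$. Then $u'=K*f'$ gives $-aA<u'/u<aB$, which proves the bounds in (d). The limits follow by repeating the computations for (a) and (b) with $K'=\ell K$ in place of $K$. At $-\infty$ the leading term is multiplied by $\ell(-\infty)=A$ if $aB\geq A$. It is multiplied by $aB$ if $aB<A$, since $\int K'e^{-aBy}\,dy=aB\int Ke^{-aBy}\,dy$. The end $+\infty$ is analogous.
\qed

\end{document}
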